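# Braid groups have infinitely many Garside structures, and all complex braid groups are Garside

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a weakly Garside group with acylindrically hyperbolic central quotient is the group of fractions of infinitely many non-isomorphic Garside monoids. This applies to every braid group $B_n$ with $n\ge3$, and so solves a problem of Birman and Brendle. It also shows that pure braid groups, all complex braid groups (including that of $G_{31}$), and all torsion-free central extensions of non-elementary hyperbolic groups by $\mathbb Z$ are Garside groups.

## 1. Introduction

We use the standard definition of a Garside monoid [Go2, Section 2]. In particular, the Garside element has finitely many divisors. A group is *weakly Garside* [Be2] if it is a vertex group of the groupoid of a Garside category with finitely many simples. Garside groups are the case of one object. A weakly Garside group has a central element $z$ given by a power of the Garside map.

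### Previous results

**Braid groups.** For general $n$, the known Garside monoids for $B_n$ are the classical one and the dual one [BKL]. Birman and Brendle asked whether there are others, and expected that there are not [BB, Open Problem 10]; see also [Go1]. There are exotic monoids for $B_3$, such as $\langle a,b\mid aba=b^2\rangle$. Gobet generalized this monoid to all torus knot groups [Go1, Go2], but its natural analogue inside $B_n$ is not Garside for $n\geq4$.

**Complex braid groups.** These are known to be Garside for well-generated reflection groups [Be3] and for the exceptional groups of rank two (see [Pi, Example 1]). For $G(de,e,n)$ with $d,e\ge2$, a structure with infinitely many simples is given in [CLL]. The braid group of $G_{31}$ is weakly Garside [Be3, Ga]. Whether it is Garside is recorded as open in [Go1].

**Negative curvature.** Picantin proved that one-relator groups with nontrivial centre are Garside [Pi]. Haettel and Huang proved that $\Gamma\times\mathbb Z$ is Garside for torsion-free surface groups $\Gamma$, and for groups with certain small cancellation or systolic presentations [HH2].

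### New results

**Theorem A.** *Let $G$ be a weakly Garside group, with central element $z$ as above. If $G/\langle z\rangle$ is acylindrically hyperbolic, then $G$ is a Garside group. Moreover, $G$ is the group of fractions of Garside monoids with arbitrarily many atoms, hence of infinitely many non-isomorphic ones.*

**Theorem B.** *Every finite-index subgroup of an irreducible spherical Artin group of rank at least two has infinitely many non-isomorphic Garside monoids. This includes $B_n$ and the pure braid group $P_n$ for all $n\ge 3$.*

**Theorem C.** *The braid group of every finite complex reflection group is a Garside group.*

**Theorem D.** *Every torsion-free central extension of a non-elementary hyperbolic group by $\mathbb Z$ has infinitely many non-isomorphic Garside monoids.*

Theorem D covers all torus knot groups, and $\Gamma\times\mathbb Z$ for every torsion-free non-elementary hyperbolic group $\Gamma$. It also gives perfect Garside groups, such as the fundamental group of the Brieskorn sphere $\Sigma(2,3,7)$. Our monoids are very large, and we do not claim that they have homogeneous presentations.

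The proof of Theorem A has two parts. Section 3 shows that if a Garside category has enough atomic loops that are far apart in its link, then its objects can be merged without changing the group. Sections 4–6 create such loops, by adding shortcuts along a free Morse subgroup and taking a Dedekind–MacNeille completion.

## 2. Lattices and germs

Let $z$ be a central element of a group $G$. A *$(G,z)$-poset* is a nonempty poset $P$ with finite intervals and a free order-preserving $G$-action with finitely many orbits, such that for all $x,y$ we have $x<zx$, and $x\le z^ky$ for some $k$. If $P$ is a lattice, we call it a *$(G,z)$-lattice*.

In a Garside groupoid, the morphisms leaving a base object form a $(G,z)$-lattice. Conversely, a $(G,z)$-lattice defines a Garside category whose objects are the orbits (compare [HH1]). If there is only one orbit, then $\{g: x\le gx\}$ is a Garside monoid with Garside element $z$ and group of fractions $G$.

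In a $(G,z)$-poset, put
$$d(x,y)=\min\{k\in\mathbb Z: x\le z^ky\},\qquad D(x,y)=d(x,y)+d(y,x),$$
$$\langle a,b\rangle_m=d(a,m)+d(m,b)-d(a,b).$$
To *shift* a point is to multiply it by a power of $z$. The function $d$ satisfies the triangle inequality, and $D$ is a metric on $P/\langle z\rangle$ with finite balls. The *excess* $\langle a,b\rangle_m$ is nonnegative, unchanged by shifts, and $1$-Lipschitz in $m$. The triangle inequality gives
$$D(a,m)\le D(a,b)+\langle a,b\rangle_m. \tag{1}$$

We use four facts about a $(G,z)$-lattice $L$.

* **(L1)** If $d(x,y)=0$, the points $x_i=y\wedge z^ix$, for $0\le i\le D(x,y)$, satisfy $x_i\le x_{i+1}\le zx_i$. They form a $D$-geodesic, the *normal path*, and $\langle x,y\rangle_{x_i}=0$. Thus $L/\langle z\rangle$ is a graph quasi-isometric to $G/\langle z\rangle$.
* **(L2)** Given $a,b,x$, there is $m$ with $\langle a,b\rangle_m=0$ and $D(x,m)\le\langle a,b\rangle_x$. Indeed, shift so that $d(a,b)=d(x,b)=0$, and take $m=a\vee x$.
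* **(L3)** $G$ is torsion-free, because a finite subgroup fixes the join of an orbit.
* **(L4)** If $z=w^k$ with $w$ central and $k\geq1$, then $\{x: x\le wx\}$ is a $(G,w)$-lattice. It is nonempty because it contains $x\wedge wx\wedge\dots\wedge w^{k-1}x$.

### Germs

A *germ* consists of a finite connected quiver, a direction-reversing involution $s\mapsto s^*$ on its arrows, and a set of *triangles*. Triangles are closed paths $(r,s,t)$, and the set of triangles is invariant under cyclic permutation. For a triangle $(r,s,t)$ we write $rs=t^*$ and $r<t^*$. We require:

* **(G1)** A triangle $(r,s,t)$ is determined by $r$ and $t$.
* **(G2)** If $r<u<v$, with $u=rs$ and $v=ut$, then $st$ is defined and $v=r(st)$.
* **(G3)** The relation $<$ is irreflexive. The arrows leaving any object $o$ form a lattice once a bottom $1_o$ and a top $\Delta_o$ are adjoined.

A $(G,z)$-lattice has a germ. Its objects are the orbits of points, and its arrows are the orbits of pairs $(x,y)$ with $x<y<zx$. We set $(x,y)^*=(y,zx)$. The triangles come from chains $x<y<w<zx$.

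We use the following standard form of the theory of Garside germs.

**Germ theorem.** *Every germ is the germ of a $(G,z)$-lattice. The group $G$ is recovered as a vertex group of the groupoid with relations $ss^*=\Delta$ for arrows and $rst=\Delta$ for triangles, and $z=\Delta$.*

To match this with the literature, adjoin the elements $1_o,\Delta_o$ and the products $ss^*=\Delta$. Cyclic symmetry and (G1)–(G3) make the partial product associative, cancellative and Noetherian, with right-lcms. It is therefore a Garside germ [DDM, Corollary 5.25], with Garside map $\Delta$. The lattice property is [DDGKM, Proposition V.2.35], and the presentation is in [DDGKM, Chapter VI].

The *link* $\Lambda$ of a germ is the comparability graph of $<$ on the set of arrows, with its path metric. Different components are at infinite distance. The *ends* of an arrow $s$ are the vertices $s$ and $s^*$ of $\Lambda$. A family of $n$ arrows is *$k$-separated* if its $2n$ ends are pairwise at distance at least $k$. An arrow $s$ is an *atom* if it is minimal, or equivalently if $s^*$ is maximal. The *factors* of $(x,y)$ are the arrows $(p,q)$ with $x\le p<q\le y$.

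## 3. Surgery on germs

Put $N=2^{44}$. This section proves the following.

**Proposition 3.1.** *Suppose the germ of some $(G,z)$-lattice has a $6$-separated family of $N$ atomic loops at one object. Then $G$ has Garside monoids with arbitrarily many atoms.*

**Lemma 3.2.** *The following operations turn a finite lattice into a lattice.*

1. *Adding a relation $u<v$ and its consequences, where $u,v$ are at distance at least $6$ in the comparability graph of the proper part.*
2. *Inserting a new finite poset $I$ between elements $u<v$, where $I\cup\{u,v\}$ is a lattice.*

*Proof.* It suffices to find joins.

(1) Let $s,t$ be proper elements. If both or neither lie below $u$, their old join is still their join. If only $s\le u$, their upper bounds are the elements that were above $s\vee t$ or above $v\vee t$. One of these two joins is the top, since otherwise $u,s,s\vee t,t,v\vee t,v$ is a path of length at most $5$. The other is the new join.

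(2) Old joins are unchanged. Two new elements have their join in $I\cup\{v\}$. The join of $i\in I$ with an old element $s$ is $i$ if $s\le u$, and is $v\vee s$ otherwise. ∎

**Lemma 3.3 (concatenation).** *Let $(a_i,b_i)$ be finitely many composable pairs of arrows. Assume that the vertices $a_i^*,b_i$ are pairwise at distance at least $6$, and that*

$(*)$ *there is no arrow $f$ such that both $f$ and $f^*$ are factors of members of $\{a_i,b_i\}_i$.*

*Then the germ can be enlarged, keeping its objects and the pair $(G,z)$, so that each product $a_ib_i$ is defined and $c_i=(a_ib_i)^*$ is an atom. If $\{a_i,b_i\}_i$ was $6$-separated, then $\{c_i\}_i$ is $6$-separated.*

*For a single pair of atoms $(a,b)$, the link gains exactly an edge between $b$ and $a^*$, a leaf $c^*$ attached to $a$, and a leaf $c$ attached to $b^*$.*

*Proof.* Lift $a_i,b_i$ to pairs $(x,y),(y,w)$ in the lattice, and let $I=[x,y]\cup[y,w]$. Stacking copies $z^kI$ on top of one another gives a $(\langle z\rangle,z)$-lattice. Its germ $J_i$ has object set $I$, and arrows $(p,q)$ and $(p,q)^*$ for $p<q$. Each chain $p<q<r$ gives a triangle, with relations
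$$(p,q)<(p,r),\qquad (q,r)<(p,q)^*,\qquad (p,r)^*<(q,r)^*. \tag{2}$$
The arrows and triangles supported in $[x,y]$ or in $[y,w]$ map to our germ. For every $i$, adjoin all the others, namely those with $p<y<r$, as new arrows and triangles. In the groupoid, the new relations define $(p,r)$ as $(p,y)(y,r)$ and are otherwise redundant. So $(G,z)$ is unchanged.

For (G1), each new arrow has a unique lift, and the map from $J_i$ is injective on arrows with a given source. The only new relations between old arrows are $u<v$ with $u\le b_i$ and $a_i^*\le v$. By the distance assumption, each arises once and was not present before.

For (G2), note that an old arrow on the left of a relation in (2) is a factor of $a_i$ or $b_i$. An old arrow on the right is the dual of such a factor. In the old germ, the arrows below a factor $(p,q)$ are the $(p,p')$ with $p<p'<q$, and the arrows above $(p,q)^*$ are the $(p',q)^*$.

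Now consider a chain of two relations, at least one of them new. If its middle arrow is new, the chain lifts to some $J_i$. If its middle arrow is old, then only one relation is new, by $(*)$, and the preceding description again lifts the chain to $J_i$. Since (G2) holds in $J_i$, it holds in the enlarged germ.

By (2), the new order is obtained in three steps:

* add the relations $b_i<a_i^*$;
* for each $p\in[x,y)$, insert a copy of $(y,w]$ between $(p,y)$ and $(x,p)^*$;
* for each $r\in(y,w]$, insert a copy of $[x,y)$ between $(r,w)$ and $(y,r)^*$.

Here $(x,x)^*=\Delta$ and $(w,w)=1$. In the first step, the edges added for $i$ join vertices within distance $1$ of $b_i$ and $a_i^*$. So the distance assumption persists for the other indices, and Lemma 3.2 gives (G3).

By (2), $c_i=(x,w)^*$ is minimal. The assignments $(p,r)\mapsto(p,y)$ and $(p,r)^*\mapsto(y,r)^*$ define a $1$-Lipschitz retraction onto the link obtained after the first step. It sends $c_i^*$ to $a_i$ and $c_i$ to $b_i^*$. If the original family was $6$-separated, these vertices are at distance at least $5$ from all added edges. This proves the separation claim. The last assertion is (2) for $I=\{x,y,w\}$. ∎

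**Lemma 3.4 (amplification).** *Suppose a germ has a $6$-separated family of $N$ atomic loops at $o$. For any $n$ and $k$, finitely many concatenations produce a $k$-separated family of $n$ atomic loops at $o$.*

*Proof.* Take $2^j$ atomic loops with distinct ends, such that ends of different loops are at distance at least $6$. Concatenate them in pairs, then concatenate the resulting atoms in pairs, and continue for $j$ rounds. Each step is allowed. Indeed, the two atoms involved come from disjoint sets of original loops, so a path between their ends contains an old path between ends of different original loops.

Call the new vertices and edges a *gadget*. A gadget meets the old link only at ends of the loops used, and these loops remain atoms. The two ends of the final atom are the tips of disjoint new pendant paths of length $j$. Consequently, the final atoms of several gadgets built from old loops form a $2j$-separated family.

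Let $E$ be a $6$-separated family of $m\ge N$ atomic loops. We successively build $2m$ gadgets with $j=3$ on members of $E$, using no member more than $32$ times. At each stage, at most $m/2$ members have been used $32$ times. A path of length at most $5$ can pass between different ends of $E$ only through gadgets. So at most $256^5$ members have an end within distance $5$ of an end of a given member. Since $m/2\ge 8\cdot256^5$, we can always choose eight suitable members greedily.

This gives a $6$-separated family of $2m$ atomic loops. Repeat until there are at least $n2^k$, and then build $n$ gadgets with $j=k$ on disjoint subfamilies. ∎

**Lemma 3.5 (merging).** *Suppose a germ has more than one object, and a $12$-separated family $E$ of at least three atomic loops at $o$. Then there is a germ with the same $(G,z)$ and one object fewer, in which all but three members of $E$ form a $12$-separated family of atomic loops.*

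*Proof.* Every arrow is a product of atoms, so there is an atom $u:o\to o'$ with $o'\ne o$. At most one member of $E$ has an end within distance $5$ of $u$. Discard it, and choose two other members $a,b$.

Identify $o$ with $o'$. This leaves the link unchanged and gives a germ. Its group is $\langle G,u\mid uz=zu\rangle$.

Now add the triangle $(a,u,b)$, whose relations are $u<a^*$, $b<u^*$ and $a<b^*$. These six vertices are pairwise at distance at least $6$, since $u^*$ lies in a different component from the others. Thus (G1) holds, and Lemma 3.2 gives (G3). Each new relation joins a minimal arrow to a maximal one, so (G2) has no new instances.

The relation $aub=z$ eliminates $u$, so the group is $G$ again. The remaining members of $E$ are still atoms. Their ends are at distance at least $6$ from the new edges, so they are still $12$-separated. ∎

*Proof of Proposition 3.1.* Use Lemma 3.4 to obtain an arbitrarily large $12$-separated family. Then apply Lemma 3.5 until one object remains. ∎

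## 4. Completing a poset

For nonempty subsets $A\le B$ of a $(G,z)$-poset, put
$$F(x)=\max_{a\in A}d(a,x)+\max_{b\in B}d(x,b).$$

**Proposition 4.1.** *Let $G$ be torsion-free, and let $P$ be a $(G,z)$-poset satisfying the following conditions.*

* **(C1)** *There is $K$ such that, for all $A\le B$ and all $x$ with $F(x)\ge K$, some $m$ satisfies $D(x,m)\le K$ and $F(m)<F(x)$.*
* **(C2)** *For each $k$ there is $k'$ such that, whenever $\langle a,b\rangle_x\le k$, some $m$ satisfies $D(x,m)\le k'$ and $\langle a,b\rangle_m=0$.*

*Then the Dedekind–MacNeille completion $\widehat P$, with its top and bottom removed, is a $(G,z)$-lattice.*

*Proof.* An element of $\widehat P$ is a pair $c=(A,B)$ of nonempty sets, where $B$ is the set of upper bounds of $A$ and $A$ is the set of lower bounds of $B$. These pairs form a lattice containing $P$. Each $c$ is the join of $A$ and the meet of $B$.

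By (C1), some $m\in P$ has $F(m)<K$. After a shift, $m\le c\le z^Km$. We show next that each interval $[x,z^kx]$ of $\widehat P$, with $x\in P$, is finite. The argument is in the spirit of Cannon's finiteness of cone types.

We claim that there is a finite set $\Phi\subset P$ such that, whenever $a\le z^kx$, $x\le b$ and $a\le b$ in $P$, some $m\in\Phi$ satisfies $a\le m\le b$. If $a\le x$ or $z^kx\le b$, take $m=x$ or $m=z^kx$.

Otherwise, note that $d(a,x)+d(x,b)\le k$. Apply (C1) to the pair $a\le z^{d(a,b)}b$ at most $k$ times, and then (C2) if necessary. This gives $m$ with $D(x,m)$ bounded and $d(a,m)+d(m,b)\le0$. Shift $m$ so that $a\le m\le b$. Then $m\not\le x$ and $z^kx\not\le m$, which leaves finitely many possibilities for $m$. This proves the claim.

For $c=(A,B)\in[x,z^kx]$, the set $B$ is therefore determined by the family of sets $\{m\in\Phi:m\ge a\}$, for $a\in A$. There are finitely many such families.

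Thus $\widehat P$ has finite intervals and finitely many orbits. The stabilizer of $c$ acts freely on the finite nonempty set $P\cap[z^{-K}c,c]$. It is therefore finite, hence trivial. The conditions on $z$ are inherited from $P$. ∎

## 5. A free subgroup with contracting cosets

Let $L$ be a $(G,z)$-lattice with $\bar G=G/\langle z\rangle$ acylindrically hyperbolic.

By [Os] and [DGO, Theorem 2.24], $\bar G$ has a hyperbolically embedded subgroup $\mathbb F\times T$, where $\mathbb F$ is free of rank $2N$ and $T$ is the maximal finite normal subgroup. This subgroup is almost malnormal [DGO, Proposition 4.33]. It is also undistorted and *Morse* [Si]: quasi-geodesics with endpoints in it stay within a distance of it that depends only on their constants.

The preimage of $T$ in $G$ is torsion-free and virtually cyclic, hence cyclic. It is normal and contains $z$, hence is central. By (L4) we may replace $z$ by a generator of this preimage. So we may assume that $T=1$, and that $\mathbb F$ is Morse and malnormal.

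Identify $G$ with an orbit in $L$. In $L/\langle z\rangle$, any geodesic between points of $\mathbb F$ is at uniformly bounded Hausdorff distance from the corresponding path in the Cayley tree of $\mathbb F$. By (L1), there is $C_0$ such that $\langle g,g'\rangle_h\le C_0$ whenever $h$ is on the tree path from $g$ to $g'$.

Let $s_1,t_1,\dots,s_N,t_N$ be a basis of $\mathbb F$. For large $m$, we can lift each $s_i^mt_i$ to an element $h_i\in G$ with
$$d(1,h_i)\geq C_0+2,\qquad d(1,h_i^{-1})\ge C_0+2.$$
This is possible because the sum of these two numbers tends to infinity, and a shift transfers units from one to the other.

The $h_i$ freely generate a group $H$. Its image in $\mathbb F$ is a free factor, so it is Morse and malnormal in $\bar G$. Write $|\cdot,\cdot|$ for the word metric of $H$. Reduced words in the $s_i^mt_i$ have no cancellation in $\mathbb F$, so
$$d(h,h')\ge2|h,h'|\qquad(h,h'\in H). \tag{3}$$

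From now on, a *coset* is a left coset $Y\subset L$ of $H\times\langle z\rangle$. Modulo $z$ it is a tree, with metric $|\cdot,\cdot|$. Let $\pi_Y$ be a nearest-point projection to $Y$ for $D$, defined modulo $z$. The next lemma is a directed version of the principle that Morse implies strongly contracting [CW2, SZ], together with the projection properties used in [BBF].

**Lemma 5.1.** *There is $C\geq 1$ such that the following hold for all cosets $Y\ne Y'$ and all $x,y\in L$. Write $\pi=\pi_Y$.*

1. *For $q\in Y$, both $\langle x,q\rangle_{\pi x}$ and $\langle q,x\rangle_{\pi x}$ are at most $C$.*
2. *If $|\pi x,\pi y|\ge C$, then $d(x,\pi x)+d(\pi x,\pi y)+d(\pi y,y)\le d(x,y)+C$. Moreover, $\langle x,y\rangle_q\le C$ for every $q$ on the tree path from $\pi x$ to $\pi y$.*
3. *The set $\pi_Y(Y')$ has diameter at most $C$.*
4. *Either $\pi_Yx$ is within $C$ of $\pi_Y(Y')$, or $\pi_{Y'}x$ is within $C$ of $\pi_{Y'}(Y)$.*

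*Proof.* Choose $M_0$ such that geodesics with endpoints in $Y$ stay within $M_0$ of $Y$.

*Claim.* For each $k$ there is $k'$ with the following property. If $p,q$ are within $M_0$ of $Y$, and $D(p,q)\ge k'$, $\langle x,q\rangle_p\le k$ and $\langle p,y\rangle_q\le k$, then
$$d(x,p)+d(p,q)+d(q,y)\le d(x,y)+k'.$$

Shift so that the three terms on the left vanish. Let $p=r_0\le\dots\le r_\ell=q$ be the normal path. The hypotheses give $d(x,r_i)\ge-k$ and $d(r_i,y)\ge-k$ for all $i$. Since $Y$ is a Morse quasi-isometrically embedded tree, all $(3,4k)$-quasi-geodesics with endpoints on this path stay within some $M=M(k)$ of it. Put $j=M+2k+1$ and $k'=4j(2j+1)$.

Suppose that $z^jx\le y$, and put $r_i'=r_i\vee z^jx\le y$. Then $D(r_i',r_{i+1}')\le1$ and $D(r_i,r_i')\le j$. For all $i$ and $l$,
$$D(r_i',r_l)\ge d(z^jx,r_l)+d(r_l,y)\ge j-2k>M.$$
Since $D(r_0',r_\ell')\ge\ell-2j$, one of the first $2j+1$ blocks of $4j$ steps of the path $(r_i')$ is a geodesic. Join its two ends by geodesics to the corresponding points $r_i$.

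The resulting path is a $(3,4k)$-quasi-geodesic. Indeed, a point on a side at distance $t$ from the corner, and a point of the block at distance $s$ from that corner, are at distance at least $\max(t-2k,s-t)$. Points on opposite sides are at distance at least $2j$, while the total length is at most $6j$. This contradicts the choice of $M$. Hence $d(x,y)>-j$, which proves the Claim.

(1) Put $p=\pi x$, shift so that $d(x,p)=d(x,q)=0$, and let $m=p\wedge q$. Then $\langle x,p\rangle_m=\langle x,q\rangle_m=0$. By (L1), $m$ is within $M_0$ of $Y$. Hence $D(x,m)\ge D(x,p)-M_0$, which gives $\langle m,x\rangle_p\le M_0$.

Apply the Claim to the points $x,m,p,x$. Either $D(m,p)<k'$, or
$$D(m,p)\le d(x,m)+d(m,p)+d(p,x)\le k'.$$
In both cases $\langle x,q\rangle_p\le k'$. The other bound follows by reversing the order.

(2) This follows from (1) and the Claim, since tree paths are uniformly close to normal paths.

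(3) Suppose $x,y\in Y'$ have distant projections. Apply (2) in both directions. Each vertex of the tree path between the projections then lies on a uniform quasi-geodesic from $x$ to $y$, so it is uniformly close to $Y'$. By malnormality, for each $g\in\bar G$ at most one vertex $q$ of $Y$ satisfies $qg\in Y'$. So the number of these vertices is bounded.

(4) Suppose $\pi_Yx$ is sufficiently far from $\pi_Y(Y')$. Applying (2) in both directions to $x$ and $\pi_{Y'}x$ gives $D(x,Y')>D(x,Y)$. This cannot also hold with $Y$ and $Y'$ exchanged. ∎

## 6. Adding shortcuts

The group $H\times\langle z\rangle$ has a one-object germ with arrows $h_i,h_i^*$ and no triangles, as in [HH2]. Its link has no edges, so Lemma 3.4 applies.

Let $Q$ be any lattice order on $H\times\langle z\rangle$ obtained from this germ by concatenations. We specify $Q$ at the end of the proof. Transport its distance $d_Q$ to all cosets.

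Since $1<h_i<z$ in $Q$, we have $D_Q(h,h')\le|h,h'|$ and $|d_Q(h,h')|\le|h,h'|$ for $h,h'\in H$. Using (3), we can enlarge $C$, independently of $Q$, so that
$$|e,f|\le d(e,f)-d_Q(e,f)\le C|e,f| \tag{4}$$
whenever $e,f$ lie in one coset. Take $C$ to be an integer and put $R=5C^2+1$.

Let $P=L\sqcup G^\sharp$, where $G^\sharp=\{g^\sharp\}$ is a new copy of $G$. Make $P$ a weighted directed graph with the following arcs:

* $x\to y$ of weight $d(x,y)$, for $x,y\in L$;
* $e^\sharp\to f^\sharp$ of weight $d_Q(e,f)$, for $e,f$ in one coset;
* $g\to g^\sharp$ and $g^\sharp\to g$, each of weight $R$.

Let $d'(a,b)$ be the infimum of the weights of walks from $a$ to $b$. Define $D'$ and $\langle\cdot,\cdot\rangle'$ from $d'$. Extend the unprimed functions $d$, $D$, $\langle\cdot,\cdot\rangle$ and $\pi_Y$ to $P$ through the map $g^\sharp\mapsto g$.

By the triangle inequality, we may assume that each maximal subwalk in $L$ or in $G^\sharp$ is a single arc. Call such an arc $e^\sharp\to f^\sharp$ a *jump* $(e,f)$. It is *inner* if the walk both enters it from $L$ and leaves it to $L$.

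### 6.1. Geodesics

**Lemma 6.1.** *Every walk from $a$ to $b$ can be replaced by a walk of no greater weight that is* taut, *meaning that:*

* *consecutive jumps lie in different cosets;*
* *inner jumps satisfy $|e,f|>10C$;*
* *every jump $(e,f)$ in a coset $Y$ satisfies $|e,\pi_Ya|\le3C$ and $|f,\pi_Yb|\le3C$.*

*The same holds if $R$ is replaced by $R-1$.*

*Proof.* Among walks of no greater weight, take one with the fewest jumps. Let these be $(e_i,f_i)$ in $Y_i$, for $1\le i\le n$. Put $Y_0=\{a\}$ and $Y_{n+1}=\{b\}$.

Suppose an arc $f_i\to y$ in $L$ follows a jump. By (4) and Lemma 5.1(1), replacing $f_i$ by $p=\pi_{Y_i}y$ lowers the weight by at least $|f_i,p|-C$. The same applies to entrances. So we may assume that $e_i$ is within $C$ of $\pi_{Y_i}(Y_{i-1})$, and that $f_i$ is within $C$ of $\pi_{Y_i}(Y_{i+1})$.

Consecutive jumps in one coset could be merged. An inner jump with $|e,f|\le10C$ could be deleted, by (4). Minimality therefore gives the first two properties.

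We show by induction that $\pi_{Y_i}a$ is within $C$ of $\pi_{Y_i}(Y_{i-1})$, hence within $3C$ of $e_i$. This is clear for $i=1$, and also for $i=2$ if $a\in Y_1^\sharp$. Suppose it holds for an inner jump $i<n$. Then $\pi_{Y_i}a$ is more than $C$ from $\pi_{Y_i}(Y_{i+1})$, so Lemma 5.1(4) gives the assertion for $i+1$. The argument for $b$ is symmetric. ∎

**Lemma 6.2.**

1. *The relation $d'(a,b)\le0$ makes $P$ a $(G,z)$-poset with distance $d'$. Each $Y^\sharp$ is order-convex, and $d'=d_Q$ on it.*
2. *If $|\pi_Ya,\pi_Yb|>2R+5C$, then every taut geodesic from $a$ to $b$ has a jump in $Y$.*
3. *For each $k$, the function $D$ is bounded on pairs with $D'\le k$.*

*Proof.* (1) A taut closed walk based in $L$ has no jumps. A taut walk between two points of $Y^\sharp$ is a single jump, by Lemma 5.1(3).

Apply these facts with $R-1$ in place of $R$. It follows that a closed walk based in $L$ with $n$ jumps has weight at least $2n$. Likewise, a walk from $e^\sharp$ to $f^\sharp$ that visits $L$, where $e,f\in Y$, has weight at least $d_Q(e,f)+2$. This proves finiteness of $d'$, antisymmetry, and the assertions about $Y^\sharp$. Also $d'(za,b)=d'(a,b)+1$. Finiteness of intervals follows from (3).

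(2) Suppose there is no jump in $Y$. For an inner jump in $Y_i$, we have $|\pi_{Y_i}a,\pi_{Y_i}b|>4C$. So one of these two points is more than $C$ from $\pi_{Y_i}(Y)$. By Lemma 5.1, the set $\pi_Y(Y_i)$ lies within $2C$ of $\pi_Ya$ or within $2C$ of $\pi_Yb$. The same is clear for jumps that are not inner.

Hence some arc $p\to q$ in $L$ has $|\pi_Yp,\pi_Yq|>2R+C$. By Lemma 5.1(2) and inequality (4), inserting a jump in $Y$ lowers the weight. This is a contradiction.

(3) We may assume that $a,b\in L$. Fix $Y$, and put $p=\pi_Ya$ and $q=\pi_Yb$. The last jump of a taut geodesic from $a$ to $q^\sharp$ starts within $3C$ of $p$. Therefore
$$d'(a,p^\sharp)+d_Q(p,q)\le d'(a,q^\sharp)+3C\le d'(a,b)+d'(b,q^\sharp)+3C.$$
Adding the symmetric inequality gives $D_Q(p,q)\le k+6C$.

So the jumps in taut geodesics from $a$ to $b$ and back have bounded length. By the proof of (1), there are at most $k/2$ of them. Replacing them by arcs in $L$ bounds $D(a,b)$. ∎

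### 6.2. The completion is a $(G,z)$-lattice

**Lemma 6.3.** *The poset $P$, with its distance $d'$, satisfies* (C1) *and* (C2).

*Proof.* Constants in this proof may depend on $Q$.

**Step 1: geodesics are thin.** Take a taut geodesic from $a$ to $b$, and subdivide its jumps along normal paths of $Q$. There is a constant $K_0$ such that each step either is an arc in $L$ or has $D$-length at most $K_0$. We claim that, for $K_0$ large enough, each vertex $p$ satisfies
$$\min\big(\langle a,m\rangle_p,\ \langle m,b\rangle_p\big)\le K_0\qquad\text{for all }m\in P. \tag{5}$$

This is clear for $p=a$ and $p=b$. Every other vertex belongs to a jump in some $Y$, or is adjacent to one. It is therefore uniformly close to the tree path $[\pi_Ya,\pi_Yb]$.

If that path has length at most $2C$, the jump is not inner, and $p$ is uniformly close to $a$ or $b$. Otherwise $p$ is uniformly close to a vertex $q$ of the path at distance at least $C$ from both ends. This vertex lies on $[\pi_Ya,\pi_Ym]$ or on $[\pi_Ym,\pi_Yb]$, so Lemma 5.1(2) proves (5).

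The first term of (5) vanishes at $a$ and the second vanishes at $b$. So for every $m$ there are consecutive or equal vertices $p,q$ with
$$\langle a,m\rangle_p\le K_0,\qquad\langle m,b\rangle_q\le K_0. \tag{6}$$

**Step 2: the gain is coarsely subadditive.** Put $\beta=d-d'$. It is unchanged by shifts, and satisfies
$$\beta\ge-2R,\qquad \beta(x,y)+\beta(y,x)=D(x,y)-D'(x,y).$$
For $p,q$ as in (6), $\beta(p,q)$ is bounded, because it vanishes on geodesic arcs in $L$. Since $p,q$ lie on a $d'$-geodesic,
$$\beta(a,b)\le\beta(a,p)+\beta(p,q)+\beta(q,b).$$
By (6), we have $\beta(a,m)\ge\beta(a,p)-2R-K_0$ and $\beta(m,b)\ge\beta(q,b)-2R-K_0$. Hence there is $K_1$ such that
$$\beta(a,b)\le\beta(a,m)+\beta(m,b)+K_1\qquad\text{for all }a,m,b. \tag{7}$$

Define
$$\omega(j)=\min\{j-D(x,m)+D'(x,m): D(x,m)\le j\}.$$
By Lemma 6.2(3), $\omega(j)\to\infty$. When $D(x,m)\le j$, we have
$$\beta(x,m)+\beta(m,x)\le j-\omega(j). \tag{8}$$

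**Step 3: (C1).** Fix $j$ with $\omega(j)>2K_1$. Let $A\le B$ in $P$, define $F$ using $d'$, and suppose $n=F(x)\ge j+K_1$. Shift $x$ so that $\max_b d'(x,b)=0$.

Using the images of our points in $L$, put $\hat a=z^{-\beta(a,x)}a$ and $\hat b=z^{\beta(x,b)}b$. Then $d(\hat a,x)\le n$ and $d(x,\hat b)\le0$. By (7), $d(\hat a,\hat b)\le K_1$. In $L$, form
$$m=x\vee\bigvee_{a\in A}z^{j-n}\hat a\ \in[x,z^jx].$$
This join exists because the interval is finite. It satisfies $d(\hat a,m)\le n-j$ and $d(m,\hat b)\le0$. By (7),
$$d'(a,m)=d(\hat a,m)+\beta(a,x)-\beta(a,m)\le n-j+\beta(m,x)+K_1,$$
$$d'(m,b)=d(m,\hat b)+\beta(x,b)-\beta(m,b)\le\beta(x,m)+K_1.$$
Now (8) gives $F(m)\le n-\omega(j)+2K_1<n$. Also $D'(x,m)\le j+4R$.

**Step 4: (C2).** Suppose $\langle a,b\rangle'_x\le k$. Choose $p,q$ as in (6) for the point $x$. By (7), a primed excess is at most the corresponding unprimed excess plus $K_1$. Thus
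$$\langle p,q\rangle'_x=\langle a,x\rangle'_p+\langle x,b\rangle'_q+\langle a,b\rangle'_x$$
is bounded in terms of $k$.

Put $j=\langle p,q\rangle_x$. By (L2), choose $m\in L$ with $D(x,m)\le j$ and $\langle p,q\rangle_m=0$. By (7) and (8),
$$0\le\langle p,q\rangle'_m\le\langle p,q\rangle'_x-\omega(j)+2K_1.$$
So $j$ is bounded in terms of $k$.

If $p\to q$ is an arc in $L$, then $\langle a,b\rangle'_m=0$, and $m$ is the required point. Otherwise $D(p,m)\le K_0$ by (1), and $p$ is the required point. ∎

By Proposition 4.1, $\widehat P$ is a $(G,z)$-lattice.

### 6.3. Separation survives completion

Let $Y=H\times\langle z\rangle$, and identify $Q$ with $Y^\sharp$. Its link $\Lambda_Q$ is the open interval $(1,z)$ of $Q$. It sits inside the corresponding interval $\widehat\Lambda$ of $\widehat P$.

**Lemma 6.4.** *There are constants $\kappa$ and $n_0$, independent of $Q$, and a set $\Omega\subset\Lambda_Q$ of size at most $n_0$, with the following property. If $u,u'\in\Lambda_Q$ are within distance $5$ in $\widehat\Lambda$, then in $\Lambda_Q$ the vertex $u$ is within $\kappa$ of $u'$ or of $\Omega$.*

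*Proof.* For $q\in Q\setminus\langle z\rangle$, define two elements using the lattice operations of $Q$:

* $q_+=z\wedge q$, after shifting $q$ so that $d_Q(1,q)=0$;
* $q_-=1\vee q$, after shifting $q$ so that $d_Q(q,1)=1$.

By (L1) and its order dual, both lie in $\Lambda_Q$. The second shift of $q$ is below the first, so $q_-\le q_+$. If $q,q'$ are adjacent in the tree, then all their shifts are comparable. Hence $q_+$ is comparable with $q'_+$, and $q_-$ with $q'_-$.

Put
$$R'=2R+5C+1,\qquad \kappa=11(2R'+1),\qquad\Omega=\{q_\pm:0<|1,q|\le2R'\}.$$
The size of $\Omega$ is bounded independently of $Q$.

*Claim.* Suppose $y\le y'$ in $P$, with $y\not\le1^\sharp$ and $z^\sharp\not\le y'$. Then there are tree vertices $e,f\ne1$, within $R'$ of $\pi_Yy$ and $\pi_Yy'$ respectively, such that $e_-\le f_+$.

If $|\pi_Yy,\pi_Yy'|<R'$, take $e=f$ to be $\pi_Yy$ or a neighbour of it. Otherwise Lemma 6.2(2) provides a jump $(e,f)$ in $Y$. After shifting, $y\le e^\sharp\le f^\sharp\le y'$. Then $d_Q(e,1)\ge1$ and $d_Q(1,f)\ge0$. Shift $e$ down and $f$ up until both are equalities. We still have $e\le f$, so neither lies in $\langle z\rangle$, and $1\vee e\le z\wedge f$. This proves the Claim.

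Let $u=u_0,\dots,u_n=u'$ be a path in $\widehat\Lambda$ with $n\le5$. Every element of $\widehat P$ is both a join and a meet of elements of $P$. So we can choose $y_i\in P$ below both $u_{i-1}$ and $u_i$, with $y_i\not\le1^\sharp$. We can also choose $y_i'\in P$ above $u_i$, with $z^\sharp\not\le y_i'$. Take $y_0'=u$ and $y_n'=u'$.

Apply the Claim to every relation in the zigzag $y_0'\ge y_1\le y_1'\ge\dots\le y_n'$. We obtain a sequence in $\Lambda_Q$ from $u=u_+$ to $u'=u'_+$. It has at most $10$ steps between comparable elements, and at most $11$ steps from $q_\pm$ to $q'_\pm$, with equal signs and $|q,q'|\le2R'$.

Consider a step of the second kind. If the tree path $[q,q']$ avoids $1$, the step has length at most $2R'$ in $\Lambda_Q$. Otherwise it starts in $\Omega$. The lemma follows. ∎

### Proof of Theorem A

By Lemma 3.4, choose $Q$ with a $(2\kappa+1)$-separated family of $2N+n_0$ atoms. Each point of $\Omega$ is within $\kappa$ of at most one end. Discard the atoms with such an end. By Lemma 6.4, at least $2N$ remain, and they form a $6$-separated family of loops in the germ of $\widehat P$.

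These loops need not be atoms of $\widehat P$, but they satisfy $(*)$. To see this, suppose $(p,q)$ is a factor of a member $a=(x,y)$, and $(q,zp)$ is a factor of a member $b=(x',y')$. Then
$$x\le p<x'\le q\le y,\qquad zx\le zp\le y'.$$
The point $x'$ lies in $P$. Convexity of the copies of $Q$, and atomicity of $a$ in $Q$, force $x'=y$. Hence $a^*\le b$, which contradicts separation.

Concatenate $2N$ of these loops in pairs. Lemma 3.3 gives a $6$-separated family of $N$ atomic loops, and Proposition 3.1 completes the proof. ∎

## 7. Applications

### Proof of Theorem B

Let $A$ be the Artin group, and let $z\in\{\Delta,\Delta^2\}$ generate its centre. Then $A/\langle z\rangle$ is acylindrically hyperbolic [CW1].

If $G$ has finite index in $A$, write $G\cap\langle z\rangle=\langle z^k\rangle$ with $k\geq1$. The classical order makes $A$ a $(G,z^k)$-lattice. The group $G/\langle z^k\rangle$ has finite index in $A/\langle z\rangle$, so it is acylindrically hyperbolic. Theorem A applies. ∎

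### Proof of Theorem C

Products of Garside groups are Garside, so we may assume that the reflection group is irreducible. For $d,n\ge2$, the braid group of $G(de,e,n)$ has finite index in the Artin group of Coxeter type $\mathsf B_n$ [BMR], so Theorem B applies. By the results recalled in the introduction, only $G_{31}$ remains. We verify the hypothesis of Theorem A for it.

**The lattice.** Let $A$ be the Artin group of type $E_8$, with its dual order and Garside element $\delta$ [Be1]. The element $\delta^{15}$ is central.

We use [Be3, Theorem 12.4]. For a regular number $r$, the $r$-th roots of $\delta^{30}$ exist and are all conjugate. The centralizer of such a root is the braid group of the centralizer of an $r$-regular element. The numbers $4$, $10$ and $20$ are regular, and $r=4$ gives $G_{31}$.

Choose a twentieth root $\eta$, conjugated so that $\eta^2=\delta^3$. Put $\rho=\eta^5$. Then $\rho^2=\delta^{15}$, and $G=C_A(\rho)$ is the braid group of $G_{31}$.

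The order automorphism $\theta x=\rho x\delta^{-7}$ commutes with $G$. It satisfies $\theta^2x=x\delta$ and $\theta^{15}x=\rho x$. Consider the sublattice
$$L=\{x\in A:x\le\theta x\}.$$
For $x\in L$, the element $u_x=x^{-1}\theta x$ is a simple element of length $4$, and it determines the $G$-orbit of $x$. Also $x_*=1\wedge\theta(1)$ lies in $L$. Thus $L$ is a $(G,\rho)$-lattice; this is a form of Bessis's Springer groupoid.

Each interval $[x,\theta x]\cong[1,u_x]$ is the noncrossing partition lattice of a parabolic subgroup of rank four. For $x_*$ this subgroup has type $A_4$. Indeed, $u_{x_*}$ commutes with $\delta^3$, so its root system is preserved by the sixth power of the Coxeter element. That power has order $5$ and no nonzero fixed vector. Among simply laced root systems of rank four, only $A_4$ has an automorphism of order $5$.

**A periodic chain.** Following an idea of [CW1], we seek a path that is normal on both sides and contains both an atom and a coatom.

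Form a finite directed graph whose vertices are the orbits of pairs $(x,y)$ with $x<y<\theta x$. Draw an edge $(x,y)\to(y,w)$ when $\theta x$ and $w$ are complements in the lattice $[y,\theta y]$.

In each such lattice, the Kreweras map $\mathsf K$ is an anti-automorphism that sends every element to a complement. The number $n(a)$ of complements of $a$ is therefore $\mathsf K$-invariant. Fix $M$ larger than all the numbers $n(a)$. Give each ordered complementary pair weight $1$, and give $(a,\mathsf Ka)$ the additional weight $M-n(a)$. Every vertex of our graph then has incoming and outgoing weight $M$. So its connected components are strongly connected.

In the noncrossing partition lattice on five points, write $\perp$ for complementarity and omit singleton blocks. Then
$$13\perp245\perp123\perp145\perp25|34\perp123.$$
This joins the atom $13$ to an odd cycle. The atom is also complementary to a coatom, so a complementarity walk of even length joins an atom to a coatom. Two elements with a common complement lie in the same component of our directed graph. Hence some closed directed path contains both an atom and a coatom.

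Lifting this path gives $g\in G$, a period $\ell$, and a chain $(x_i)_{i\in\mathbb Z}$ with $x_{i+\ell}=gx_i$ and
$$x_{i+1}\wedge\theta x_{i-1}=x_i,\qquad x_{i+1}\vee\theta x_{i-1}=\theta x_i. \tag{9}$$

**Contraction.** Define $d$ and $D$ using $\theta$ in place of $z$. The group $G/\langle\rho\rangle$ acts properly on the graph $L/\langle\theta\rangle$.

For $y\in L$, the *slope* of $y$ at step $i$ is the pair of increments of $d(x_\bullet,y)$ and $d(y,x_\bullet)$ from $i-1$ to $i$. It lies in $\{0,1\}\times\{-1,0\}$. By (9), both coordinates are nondecreasing in $i$. We make two observations.

* *If $\theta x_{i-1}$ covers $x_i$, the second coordinate for $y$ is $0$, and the first coordinate for $y'$ is $0$, then $\langle y,y'\rangle_{x_i}=0$.* Shift so that $y\le x_{i-1}$, $\theta y\not\le x_i$, $x_i\le y'$ and $\theta x_{i-1}\not\le y'$. Then $x_i\vee\theta y=\theta x_{i-1}$, so $\theta y\not\le y'$.
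* *If $x_i$ covers $x_{i-1}$, the first coordinate for $y$ is $1$, and the second coordinate for $y'$ is $-1$, then $\langle y',y\rangle_{x_i}=0$.* Shift so that $y'\le x_i$, $y'\not\le x_{i-1}$, $x_{i-1}\le y$ and $x_i\not\le y$. Then $x_{i-1}\vee y'=x_i$, so $y'\not\le y$.

Taking $y=y'$ shows that neither slope $(0,0)$ nor slope $(1,-1)$ can persist for a full period. So the convex function $i\mapsto D(y,x_i)$ attains its minimum on an interval of length less than $\ell$. The slope is $(0,-1)$ before this interval and $(1,0)$ after it. Taking $y=x_0$ shows that the chain is a geodesic.

Suppose the minimizing interval of $y$ ends more than a period before that of $y'$ begins. Both observations then apply, and give
$$D(y,y')=D(y,x_i)+D(x_i,y')$$
for all $i$ between the two intervals. It follows that balls disjoint from the chain have uniformly bounded projection to it. That is, $g$ is strongly contracting.

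A group acting properly with a strongly contracting element is virtually cyclic or acylindrically hyperbolic [BBF, Theorem H; Os]. The group $G/\langle\rho\rangle$ is not virtually cyclic, because the pure braid group of $G_{31}$ has first Betti number $60$. Theorem A applies. ∎

### Proof of Theorem D

Let $z$ generate the kernel, and put $\Gamma=G/\langle z\rangle$. By Theorem A and Proposition 4.1, it suffices to find a $(G,z)$-poset satisfying (C1) and (C2).

The Euler class of the extension is bounded [NR]. So there are a constant $E$ and a function $\mu:G\to\mathbb Z$ with
$$\mu(1)=0,\qquad\mu(zg)=\mu(g)+1,\qquad|\mu(gh)-\mu(g)-\mu(h)|\le E.$$
Lift a finite symmetric generating set of $\Gamma$ to a set $S$ on which $\mu\ge E+1$. There is $\lambda$ such that $n\le\mu(w)\le\lambda n$ for every positive word $w$ of length $n$ in $S$. Declare $x\le y$ if $x^{-1}y$ lies in the monoid generated by $S$ and $z$. This makes $G$ a $(G,z)$-poset.

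The element $x^{-1}z^{d(x,y)}y$ is a positive word in $S$. Call the corresponding path in $\Gamma$ *optimal*. Its vertices have excess zero, and its subpaths are optimal. Its length is at most $d(x,y)+\mu(x^{-1}y)$, which is at most $\lambda$ times the word distance in $\Gamma$.

Hence optimal paths are uniform quasi-geodesics, and $D$ is quasi-isometric to the word metric. Triangles of optimal paths are therefore uniformly slim. Below, $O(1)$ depends only on these data.

**(C2).** Choose $m$ on an optimal path from $a$ to $b$, within $O(1)$ of optimal paths from $a$ to $x$ and from $x$ to $b$. Then
$$0=\langle a,b\rangle_m=\langle a,b\rangle_x+\langle a,x\rangle_m+\langle x,b\rangle_m-D(x,m).$$
So $D(x,m)\le\langle a,b\rangle_x+O(1)$.

**(C1).** Let $\alpha=\max_a d(a,x)$ and $\alpha'=\max_b d(x,b)$, attained at $a_0$ and $b_0$. Fix a large constant $j_0$, and suppose $F(x)=\alpha+\alpha'$ is much larger still. Choose $m$ on an optimal path from $a_0$ to $x$, with $j=D(x,m)$ between $j_0$ and $j_0+O(1)$.

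Call $a$ *critical* if $d(a,x)>\alpha-j$, and call $b$ critical if $d(x,b)>\alpha'-j$. For critical $a$ and $b$, we have $\langle a,b\rangle_x\ge F(x)-2j$. So optimal paths from $a$ to $b$ stay far from $x$. Apply slimness first to the pairs $(a_0,b)$ and then to the pairs $(a,b_0)$. It shows that the optimal paths between $x$ and all critical points pass within $O(1)$ of $m$. Thus
$$d(a,m)\le\alpha-d(m,x)+O(1),\qquad d(m,b)\le\alpha'-d(x,m)+O(1).$$
For noncritical points, the same bounds follow from the triangle inequality. Hence $F(m)\le F(x)-j+O(1)<F(x)$. ∎
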